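\documentclass{amsart}

\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=red,citecolor=blue]{hyperref}

\DeclareMathOperator{\rH}{H}
\DeclareMathOperator{\rZ}{Z}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\ad}{ad}
\newcommand{\bQ}{{\mathbb Q}}
\newcommand{\bZ}{{\mathbb Z}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\bC}{{\mathbb C}}
\newcommand{\bM}{{\mathbb M}}
\newcommand{\fu}{{\mathfrak u}}
\newcommand{\fX}{{\mathfrak X}}
\newcommand{\dD}{{\mathcal D}}
\newcommand{\sB}{{\mathsf B}}
\newcommand{\sD}{{\mathsf D}}
\newcommand{\rd}{{\mathrm d}}
\newcommand{\deR}{{\rm dR}}
\newcommand{\pst}{{\rm pst}}
\newcommand{\cris}{{\rm cris}}
\newcommand{\new}{{\rm new}}
\newcommand{\et}{\mathrm{\acute{e}t}}
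\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\llbrack}{[\![}
\newcommand{\rrbrack}{]\!]}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem*{thm*}{Theorem}
\newtheorem*{conj*}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Transversality of pro-unipotent Kummer maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\setcounter{tocdepth}{1}

\begin{abstract}
Kim's Conjecture, in its scheme-theoretic form, predicts that the $S$-integral points of the thrice-punctured line are the only solutions of the Chabauty--Kim equations in large depth, and that each is a simple solution. For the latter to hold, the local pro-unipotent Kummer map must meet the global Selmer scheme transversally. We prove this transversality unconditionally, at every rational point, over every totally real field and for every odd prime~$p$, with no good reduction hypothesis. The same statement follows Zariski-locally on smooth varieties of any dimension. The proof continues cohomology classes analytically from the unipotent fundamental group to a tower of hypergeometric abelian varieties, whose adjoint Selmer groups vanish by a theorem of Newton--Thorne.
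\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}\label{s:intro}

Fix a number field~$F$, a prime~$p$, a smooth geometrically connected variety~$Y/F$ and a point $x\in Y(F)$. We write~$U_N$ for the largest $N$-step unipotent quotient of the $\bQ_p$-pro-unipotent \'etale fundamental group of~$Y_{\overline F}$ based at~$x$, and~$\fu_N$ for its Lie algebra. Let~$\Sigma$ be any finite set of places, containing those above~$p$ and~$\infty$, outside which the~$U_N$ are unramified, and let~$G_\Sigma$ be the Galois group of the largest extension of~$F$ unramified outside~$\Sigma$. The Chabauty--Kim method \cite{kim:siegel,kim:selmer} studies the intersection of the two maps
\[
\prod_{v\mid p}Y(F_v)\xrightarrow{\ j\ }\prod_{v\mid p}\rH^1(G_v,U_N)\xleftarrow{\ \loc\ }\rH^1(G_\Sigma,U_N)\,.
\]
Here~$j$ is the pro-unipotent Kummer map and~$\loc$ is a morphism of affine $\bQ_p$-schemes. The Selmer scheme is a subscheme of $\rH^1(G_\Sigma,U_N)$, and a \emph{Kim function} is the pullback along~$j$ of a regular function vanishing on its image. Kim functions vanish at integral points.

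The existence of non-zero Kim functions is by now well understood over~$\bQ$. It was proved for the thrice-punctured line $X=\bP^1\smallsetminus\{0,1,\infty\}$ by Kim \cite{kim:siegel}, for curves with CM Jacobian by Coates--Kim \cite{coates-kim}, and for all pointed projective curves of genus~$\geq2$, at odd primes of good reduction, by Zehavi \cite{zehavi}. The main open question is whether these functions are sharp.

\begin{conj*}[{\cite[\S8.1]{bdckw}, \cite[Conjecture~2.18]{cdl}}]
Let~$S$ be a finite set of primes and $p\notin S$. For $N\gg0$, the ideal of Kim functions on~$X(\bZ_p)$ vanishes exactly at the points of~$X(\bZ[1/S])$, and each of these is a simple root.
\end{conj*}

The set-theoretic assertion has been verified by computer for $S=\{2\},\{3\},\{2,3\}$ and $p<1000$ \cite{cdl}, and a refined variant is known for $S=\{2\}$ and all odd~$p$ \cite{bkl}. This paper concerns the assertion about multiplicities.

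The map~$j$ is analytic near~$x$, whatever the reduction of~$Y$. This follows from the work of Betts \cite{betts}, as we explain in \S\ref{s:derivative}. We say that~$j$ is \emph{transverse at~$x$ in depth~$N$} if its derivative induces an injection
\begin{equation}\label{eq:transverse}
\rd j\colon\bigoplus_{v\mid p}F_v\otimes_FT_xY\longrightarrow\Bigl(\bigoplus_{v\mid p}\rH^1(G_v,\fu_N)\Bigr)\Big/\loc\bigl(\rH^1(G_\Sigma,\fu_N)\bigr)\,.
\end{equation}
In other words, no non-zero first-order displacement of~$x$ is matched by a first-order deformation of its global Galois cohomology class. In the setting of the conjecture, this is necessary for~$x$ to be a simple root.

Transversality is not a consequence of dimension inequalities. Those bound the size of the global subspace, whereas here one specific vector must be shown to lie outside it. In coordinates, this amounts to the non-vanishing of a determinant of $p$-adic periods. Our main theorem establishes it in complete generality for~$X$ over totally real fields at odd primes.

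\begin{thm}\label{thm:main}
Let~$F$ be totally real and~$p$ odd. For every $x\in X(F)$ and every~$\Sigma$, the pro-unipotent Kummer map of $X=\bP^1\smallsetminus\{0,1,\infty\}$ is transverse at~$x$ in all sufficiently large depths.
\end{thm}

We impose no local conditions on the global classes. The prime~$p$ may be irregular or ramified in~$F$, and~$x$ need not be integral at~$p$. By functoriality we obtain a statement in all dimensions.

\begin{thm}\label{thm:varieties}
Let~$F$ be totally real, $p$ odd, $Y/F$ a smooth geometrically connected variety and $x\in Y(F)$. Assume that the differentials of $F$-morphisms $Y\to X$ span the cotangent space at~$x$. Then for every~$\Sigma$, the pro-unipotent Kummer map of~$Y$ is transverse at~$x$ in all sufficiently large depths. The assumption holds at every rational point of~$M_{0,n}$, and it holds for arbitrary~$(Y,x)$ once~$Y$ is replaced by any small enough Zariski neighbourhood of~$x$.
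\end{thm}

When localisation is a closed immersion, transversality produces a Kim function with a simple zero. To state this, take $F=\bQ$ and identify the depth~$1$ Selmer scheme of~$X$ with $(\bZ[1/S]^\times\otimes\bQ_p)^2$, so that the class of~$x$ is $(x,1-x)$. For a linear subspace~$H$, let~$\Sel_N^H$ be its preimage in the depth~$N$ Selmer scheme.

\begin{thm}\label{thm:simple}
Let $p\notin S$ be an odd regular prime and $x\in X(\bZ[1/S])$. Let~$H$ be a subspace which contains $(x,1-x)$ and on which $(\log_p,\log_p)$ is injective. Then for $N\gg0$, some Kim function for~$\Sel^H_N$ has a simple zero at~$x$.
\end{thm}

For $S=\{2\}$ one can take~$H$ to be the whole space, which proves the multiplicity assertion of the conjecture for all odd regular~$p$. If $\#S=2$ and~$x$ reduces to different cusps at the two primes, then Theorem~\ref{thm:simple} applies to the corresponding component of the refined Selmer scheme of \cite{betts-dogra}.

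\begin{rmk}
These results fall short of the conjecture in two ways. They do not exclude non-integral roots. Also, for general~$S$ we do not know that the tangent space to the image of the Selmer scheme is the image of its tangent space, and this is what would be needed to deduce simplicity of roots from Theorem~\ref{thm:main}.
\end{rmk}

\begin{rmk}
The study of the derivative of~$\loc$ by global duality goes back to \cite{kim:tangential}. In that language, Theorem~\ref{thm:main} for $F=\bQ$ says that some class in $\rH^1(G_\Sigma,\fu_N^\vee(1))$, locally trivial away from~$p$, pairs non-trivially with the tangent line at~$x$. This is the non-abelian counterpart of an annihilating differential which does not vanish at~$x$.
\end{rmk}

\subsubsection*{Outline of the proof}

We do not try to compute any periods in finite depth. Instead we use a rank~$2$ local system on~$X$ with coefficients in $R=\bZ_p\llbrack y\rrbrack$, on which the Galois group acts semilinearly. Modulo powers of~$y$ it is unipotent, and so is controlled by the~$U_N$. At the points $y=\zeta+\zeta^{-1}-2$, with~$\zeta$ of order~$p^n$, it is the Tate module~$V_n$ of an abelian variety with real multiplication. Three statements then give the theorem.
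\begin{enumerate}
\item[a)] A tangent vector at~$x$ deforms the local Galois representation to first order, and this deformation is an analytic function of~$y$ (\S\ref{s:derivative}).
\item[b)] For large~$n$, the resulting deformation of~$V_n$ is de Rham, and is non-trivial if the tangent vector is non-zero (\S\ref{s:local}).
\item[c)] If the deformation is global modulo every power of~$y$, then the deformation of~$V_n$ is global for large~$n$. Being de Rham, it is then trivial (\S\ref{s:global}).
\end{enumerate}
Both parts of~c) rest on potential automorphy \cite{blggt} and on the vanishing of adjoint Selmer groups proved by Newton--Thorne \cite{newton-thorne}.

Several ingredients have a history. Interpolating Tate modules along a tower of curves is an idea of Ihara \cite{ihara}, of which hypergeometric versions appear in \cite{furusho,asakura-otsubo}. The abelian varieties we use are those of \cite{ttv,darmon}. Step~b) compares the motion of the Hodge filtration with the automorphisms of a $(\varphi,N,G_K)$-module, in the manner of Lawrence--Venkatesh \cite{lawrence-venkatesh}, and the affinoids in its proof are modelled on those of Coleman--McCallum \cite{coleman-mccallum}. Iwasawa modules are used in \cite{coates-kim,zehavi} to bound dimensions; here they are used to transport a single class.

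\subsection{Notation}

From now on~$p$ is odd and~$F$ is totally real. For a finite extension~$K$ of~$\bQ_p$ we denote by~$G_K$ its absolute Galois group, which is topologically finitely generated, and by~$\bC_K$ a completed algebraic closure. We abbreviate $G_v=G_{F_v}$ and $\sB_e=\sB_\cris^{\varphi=1}$. All cocycles are continuous. The cocycle of a path~$\delta$ starting at~$x$ is $\sigma\mapsto\delta^{-1}\sigma(\delta)$. Estimates such as $O(p^m)$ refer to the $p$-adic norm and are uniform in the Galois variable~$\sigma$.

\section{The derivative of the $\bQ_p$-pro-unipotent Kummer map}\label{s:derivative}

In this section~$K$ is a finite extension of~$\bQ_p$, $Y/K$ is a smooth geometrically connected variety and $x\in Y(K)$.

\subsection{Local analyticity}

The following consequence of Betts' comparison theorem is anticipated in \cite[Remark~1.6]{betts}.

\begin{lem}\label{lem:analytic}
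For $x'\in Y(K)$ near~$x$ there are cocycles $b_{x'}\colon G_K\to U_N(\bQ_p)$ representing~$j(x')$, with $b_x=1$, such that $x'\mapsto\log b_{x'}$ is a $\bQ_p$-analytic map into a finite-dimensional space of continuous functions $G_K\to\fu_N$.
\begin{proof}
Let~$x'$ range over a small polydisc around~$x$. By \cite[Theorems~1.4 and~6.1 and \S7]{betts} there is a $G_K$-invariant $\sB_e$-valued \'etale path~$\gamma_{x'}$ from~$x$ to~$x'$ which corresponds to parallel transport under the comparison isomorphism. Choose $K$-rational de Rham paths~$h_{x'}$ in the zeroth step of the Hodge filtration, analytic in~$x'$ and with $h_x=1$. (For $Y=X$ one can take the canonical de Rham paths.) The comparison isomorphism is filtered, so~$h_{x'}$ is an invariant $\sB_\deR^+$-valued \'etale path. The element $g_{x'}=\gamma_{x'}^{-1}h_{x'}\in U_N^\deR(K)$ is analytic in~$x'$.

Choose a $\bQ_p$-linear complement~$\sB'$ to~$\bQ_p$ in~$\sB_e$, so that $\sB_\deR=\sB'\oplus\sB_\deR^+$. For any $\bQ_p$-algebra~$A$, induction along the central series shows that each element of $U_N(\sB_\deR\otimes A)$ is uniquely a product~$ed$ with $\log e\in\fu_N\otimes\sB'\otimes A$ and $d\in U_N(\sB_\deR^+\otimes A)$. Apply this to the universal point of the Weil restriction of~$U_N^\deR$ to~$\bQ_p$. This point is $G_K$-invariant, so
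\[
b(\sigma):=e^{-1}\sigma(e)=d\,\sigma(d)^{-1}\in U_N(A)\,.
\]
Thus $\log b(\sigma)$ is a polynomial function on the Weil restriction, of bounded degree, whose coefficients are continuous in~$\sigma$. Specialising at~$g_{x'}$ gives the cocycle of the path $\gamma_{x'}e=h_{x'}d^{-1}$, which is defined over $\sB_e\cap\sB_\deR^+=\bQ_p$.
\end{proof}
\end{lem}

\begin{defi}
For $\xi\in T_xY$, we let $\rd j(\xi)\in\rH^1(G_K,\fu_N)$ be the class of the derivative of~$\log b_{x'}$ at~$x$ in the direction~$\xi$.
\end{defi}

This is $\bQ_p$-linear in~$\xi$. The graded pieces of~$U_N$ have no $G_K$-invariants: for~$X$ they are sums of copies of~$\bQ_p(k)$ with $k\geq1$, and in general this follows from weight--monodromy \cite{betts-litt}. So $\rH^1(G_K,U_N)$ is an affine scheme \cite{kim:siegel}, and~$\rd j$ is the derivative of~$j$ in the usual sense. It can be computed with other cocycles, as follows.

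\begin{lem}\label{lem:other_cocycles}
Let $Y=X$ and let $x_m\in X(K)$ satisfy $p^{-m}(x_m-x)\to\xi$, where~$m$ runs through an infinite set of positive integers. Let~$c_m$ be cocycles representing~$j(x_m)$ with $\log c_m=O(p^m)$. Then along a subsequence, $p^{-m}\log c_m$ converges uniformly to a cocycle representing~$\rd j(\xi)$.
\begin{proof}
Write $c_m(\sigma)=u_m^{-1}b_{x_m}(\sigma)\sigma(u_m)$. We claim that $\log u_m=O(p^m)$. Suppose inductively that $u_m=u'_mu''_m$, where $\log u'_m=O(p^m)$ and~$u''_m$ lies in the $k$th term of the central series. In the $k$th graded piece we then have $\sigma(u_m'')-u_m''=O(p^m)$. This piece has no invariants, so the image of~$u''_m$ in it is~$O(p^m)$, and the induction continues.

Now pass to a subsequence along which $p^{-m}\log u_m$ has a limit~$w$. Then $p^{-m}\log c_m$ tends to the derivative of~$\log b_{x'}$ plus the coboundary of~$w$.
\end{proof}
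\end{lem}

\subsection{Monodromy on small discs}

We will also differentiate local systems of infinite rank. For this we need a $p$-adic substitute for the triviality of prime-to-$p$ coverings of a disc, which underlies the case $\ell\neq p$ of \cite{betts}. For $r\in\bQ$, let~$\Delta(r)$ be the closed disc over~$\bC_K$ with centre~$x$ and radius~$p^{-r}$, and let~$\pi(r)$ be its profinite \'etale fundamental group based at~$x$.

\begin{lem}\label{lem:lipschitz}
Let~$A$ be a $p$-adically complete, $p$-torsion-free associative $\bZ_p$-algebra, and let $\rho\colon\pi(r_0)\to A^\times$ be a homomorphism which is continuous for the $p$-adic topology. Then there is an integer~$c$ such that $\rho(\pi(m))\subseteq1+p^{m-c}A$ for all large~$m$.
\begin{proof}
Fix an isomorphism $\bZ_p\cong\bZ_p(1)$ and lift a basis of~$A/p$ to~$A$, so that each~$A/p^k$ is free over~$\bZ/p^k$ on this basis. Suppose that $\rho\equiv1$ modulo~$p^k$ on~$\pi(r)$. Then $p^{-k}(\rho-1)$ is a homomorphism $\pi(r)\to A/p^k$. As the disc has trivial Picard group, each coordinate of this homomorphism is the Kummer class of a unit~$f_i$ on~$\Delta(r)$ with $f_i(x)=1$. Such a unit satisfies $\|f_i-1\|<1$. Call~$(r,k)$ \emph{good} if we are in this situation and the~$f_i$ can be chosen with $\|f_i-1\|\leq|p|$.

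A finite \'etale covering splits near~$x$, so $\rho\equiv1$ modulo~$p^2$ on some~$\pi(r)$, and then $(r+1,2)$ is good. Since $\sum_kp^{1-k}$ converges in~$\mathbb R$, it is enough to prove that if~$(r,k)$ is good and $k\geq2$, then $(r+1+p^{1-k},k+1)$ is good.

On~$\Delta(r+1)$ we have $\|f_i-1\|\leq|p|^2$, so $f_i=g_i^p$ with $g_i(x)=1$ and $\|g_i-1\|\leq|p|$. Hence $\rho\equiv1$ modulo~$p^{k+1}$ on~$\pi(r+1)$. The units~$f_i'$ attached to $(r+1,k+1)$ have the same Kummer classes modulo~$p^{k-1}$ as the~$g_i$, so
\[
f_i'=g_i\,h_i^{p^{k-1}}
\]
for units~$h_i$ on~$\Delta(r+1)$ with $h_i(x)=1$. On $\Delta(r+1+p^{1-k})$ we have $\|h_i-1\|^{p^{k-1}}\leq|p|$. As $h_i^{p^{k-1}}-1\equiv(h_i-1)^{p^{k-1}}$ modulo~$p$, we get $\|f_i'-1\|\leq|p|$ on this disc.
\end{proof}
\end{lem}

\section{The hypergeometric local system}\label{s:family}

Fix $x\in X(F)$ and a real place of~$F$. The point~$x$ lies on one of the three arcs of~$X(\mathbb R)$. So we may choose a coordinate~$t$, defined over~$\bQ$, in which the cusps are $1,-1,\infty$ and $|t(x)|>1$ at this place. We identify points with their $t$-coordinates. Then
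\[
s^2-2xs+1=(s-\alpha)(s-\beta),\qquad\beta=\alpha^{-1},
\]
where $\alpha$ is \emph{not a root of unity}.

For $q=p^n$, consider the family over~$X$ of smooth projective curves of genus~$q-1$
\[
C_{q,t}\colon\ w^2=z^{2q}-2tz^q+1\,.
\]
The group~$\mu_q$ acts by scaling~$z$. The involution $\iota(z,w)=(z^{-1},z^{-q}w)$ satisfies $\iota\zeta=\zeta^{-1}\iota$. The \emph{new} part of a $\bQ_p[\mu_q]$-module is the summand on which~$\mu_q$ acts through faithful characters. Let~$C^\circ_{q,t}$ be the complement of the four points above $z=0,\infty$. These points are fixed by~$\mu_q$, and $C_{q,t}^\circ\to C_{1,t}^\circ$ is a $\mu_q$-torsor.

Put $\widetilde R=\bZ_p\llbrack\bZ_p(1)\rrbrack=\bZ_p\llbrack u-1\rrbrack$, where~$u$ generates~$\bZ_p(1)$, and let~$\iota$ act by $u\mapsto u^{-1}$. Its ring of invariants is $R=\bZ_p\llbrack y\rrbrack$ with $y=u+u^{-1}-2$. The group $\Gamma=\Gal(F(\mu_{p^\infty})/F)$ acts on both rings. For~$\zeta$ of order~$q>1$, let~$\Psi_n\in R$ be the minimal polynomial of $\zeta+\zeta^{-1}-2$, and set
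\[
E_n=(R/\Psi_n)[1/p]=\bQ_p(\zeta+\zeta^{-1})\,,\qquad F_n=F(\zeta+\zeta^{-1})\,.
\]
The ideals~$(y)$ and~$(\Psi_n)$ are $\Gamma$-stable.

\begin{defi}
Let~$\widetilde\bM$ be the pro-local system on~$X$ with fibres $\varprojlim_n\rH_1(C^\circ_{p^n,\bar t},\bZ_p)$, and let $\bM=\widetilde\bM^\iota$. We write~$\widetilde M$ and~$M$ for their fibres at~$x$, and
\[
\rho\colon\pi_1^\et(X_{\overline F},x)\to\GL_R(M)
\]
for the monodromy representation. The group~$G_F$ acts semilinearly on~$M$, and hence on the module $W=\End_R^0(M)$ of trace zero endomorphisms. We put $V_n=M\otimes_RE_n$ and $W_n=W\otimes_RE_n$.
\end{defi}

The trace makes sense by the first part of the next lemma.

\begin{lem}\label{lem:family}\leavevmode
\begin{enumerate}
\item $M$ is free of rank~$2$ over~$R$.
\item The action of~$G_F$ on~$M$ is finitely ramified, and~$G_{F(\mu_p)}$ acts through a pro-$p$ group.
\item The representation~$\rho$ on $(M/y^k)[1/p]$ factors through~$U_{2k}$, compatibly with Galois actions.
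\item $V_n$ is the rational Tate module of an abelian variety~$J_n/F$ of dimension $\phi(q)/2$, on which $\bQ(\zeta+\zeta^{-1})$ acts up to isogeny over~$F_n$. The same description holds for every fibre of~$\bM$.
\end{enumerate}
\begin{proof}
The curve~$C_{1,x}^\circ$ is a conic minus four points, on which~$z$ has simple zeros. Its topological fundamental group therefore has a free basis of three loops around which~$z$ has winding numbers $1,0,0$. Hence~$\widetilde M$ is the kernel of $(u-1,0,0)\colon\widetilde R^3\to\widetilde R$. It is free of rank~$2$, and $\widetilde M/(u-1)$ embeds in $\rH_1(C^\circ_{1,\bar x},\bZ_p)$. The two eigenspaces of~$\iota$ are summands of~$\widetilde M\cong R^4$, and multiplication by $u-u^{-1}$ embeds each in the other. This proves~(1).

The four punctures of the conic are sections over~$X$. So the arithmetic fundamental group of~$X$ acts on $\rH_1(C^\circ_{1,\bar x},\bZ_p)$, and hence on $\widetilde M/(u-1)$, by the cyclotomic character. It follows that~$G_{F(\mu_p)}$ acts trivially on the graded pieces of the $(p,u-1)$-adic filtration of~$\widetilde M$, and that the geometric fundamental group acts trivially on those of the $(u-1)$-adic filtration. Since~$M/y^k$ is a summand of $\widetilde M/(u-1)^{2k}$, we get~(3). We also get~(2), because all the~$C_{q,x}^\circ$ have good reduction wherever~$x$ is integral and $2p(x^2-1)$ is a unit.

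Finally, $\widetilde M\otimes_{\widetilde R}\bQ_p(\zeta)$ is the new part of $\rH_1(C_{q,\bar x}^\circ,\bQ_p)$. As the punctures are fixed by~$\mu_q$, this is also the new part of $\rH_1(C_{q,\bar x},\bQ_p)$. For~(4), take~$J_n$ to be the $\iota$-invariant part of the new part of the Jacobian, with the endomorphism $[\zeta]+[\zeta^{-1}]$.
\end{proof}
\end{lem}

As for any abelian variety with real multiplication of this dimension, the $E_n$-linear representation~$V_n$ of~$G_{F_n}$ has cyclotomic determinant and two distinct Hodge--Tate weights at every embedding. The same is true of the other fibres of $\bM\otimes_RE_n$.

\section{Hypergeometric representations of local Galois groups}\label{s:local}

Fix a place~$v\mid p$. In this section we show that moving the point~$x$ changes~$V_n$ to first order as a representation of~$G_v$. Let~$\rho_n$ denote the monodromy representation on~$V_n$.

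\begin{prop}\label{prop:local}
The following hold for all sufficiently large~$n$.
\begin{enumerate}
\item $W_n$ has no non-zero Galois invariants over any extension of $F_v(\zeta+\zeta^{-1})$ of degree at most~$2$.
\item Let $\xi\in F_v$. For~$m$ in an infinite set of positive integers, let~$c_m$ be the cocycle of a profinite \'etale path from~$x$ to $x+p^m\xi$. Suppose that $p^{-m}(\rho_n(c_m)-1)$ converges uniformly to a cocycle $\theta\colon G_v\to\End_{E_n}(V_n)$. Then the class of the trace zero part of~$\theta$ lies in $\rH^1_g(G_v,W_n)$, and it is non-zero if $\xi\neq0$.
\end{enumerate}
\end{prop}

We use two results from $p$-adic Hodge theory.

First, smooth dagger varieties over a $p$-adic field~$K$ have functorial Hyodo--Kato cohomology groups. These carry $\varphi$, $N$ and an action of~$G_K$, and become naturally isomorphic to de Rham cohomology over~$\bC_K$. For proper varieties they agree with~$\sD_\pst$ of \'etale cohomology, compatibly with the de Rham comparison \cite{colmez-niziol:one,colmez-niziol:two}.

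Second, fix a finite Galois extension~$K'/K$ and a range of Hodge--Tate weights. In the rigid generic fibre of a framed deformation space for~$G_K$, there is a closed subspace whose points in finite $\bQ_p$-algebras are the representations which become crystalline over~$K'$ with weights in this range. Over it, the filtered $(\varphi,\Gal(K'/K))$-modules form a vector bundle filtered by subbundles, compatibly with specialisation \cite[\S\S2.5--2.7]{kisin}; see also \cite{bellovin}.

\subsection{The filtered module}

Put
\[
e_\alpha=\frac{\alpha}{\alpha-\beta}\,,\qquad c_\alpha=\sqrt{\alpha(\alpha-\beta)}\,,
\]
and define $e_\beta,c_\beta$ by exchanging~$\alpha$ and~$\beta$. Let~$K$ be a finite extension of~$F_v$ containing $\alpha,c_\alpha,c_\beta$, and put $K_n=K(\mu_q)$. Fix a radius $\eta\in p^{\bZ}$ with $\eta$, $\eta|e_\alpha|$ and $\eta|e_\beta|$ all less than~$1$, and take~$n$ so large that $|q|<\eta$. Constants implicit in~$O(q)$ will not depend on~$n$.

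Let $0<i<q$ with $p\nmid i$. The eigenspace $\rH^1_\deR(C_{q,x})_i$ on which~$\zeta\in\mu_q$ acts as~$\zeta^i$ has dimension~$2$, and its Hodge line is spanned by $\omega_i=z^{i-1}\rd z/w$. We compare~$C_{q,x}$ with the smooth projective curve
\[
Z_\alpha\colon\ \tilde w^2=z^q/\alpha-1\,.
\]
This has a single point at infinity, so the form $\omega_i^\alpha=z^{i-1}\rd z/\tilde w$ defines a class in the one-dimensional space $\rH^1_\deR(Z_\alpha)_i$. Define
\[
\Phi_i(e)=\sum_{k\geq0}\binom{-1/2}{k}(-qe)^k\prod_{l=0}^{k-1}\frac{l+\frac12}{i+q(l+\frac12)}\ \in\ 1+qe\,\bZ_p\llbrack qe\rrbrack\,.
\]

\begin{lem}\label{lem:splitting}
For large~$n$ there is a $\mu_q$-equivariant isomorphism of $(\varphi,N,G_{K_n})$-modules
\[
\sD_\pst\bigl(\rH^1_\et(C_{q,x})\bigr)^\new\xrightarrow\sim\sD_\pst\bigl(\rH^1_\et(Z_\alpha)\bigr)^\new\oplus\sD_\pst\bigl(\rH^1_\et(Z_\beta)\bigr)^\new\,,
\]
not respecting Hodge filtrations, whose effect on de Rham cohomology satisfies
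\begin{equation}\label{eq:periods}
\omega_i\longmapsto\bigl(c_\alpha^{-1}\Phi_i(e_\alpha)\,\omega_i^\alpha,\ c_\beta^{-1}\Phi_i(e_\beta)\,\omega_i^\beta\bigr)\,.
\end{equation}
The same holds, for the same values of~$n$, at all points $x'\in X(K)$ close to~$x$.
\begin{proof}
Put $\nu=z^q/\alpha-1$. The equation of~$C_{q,x}$ reads $w^2=c_\alpha^2\,\nu(1+e_\alpha\nu)$. So the substitution $w=c_\alpha\tilde w(1+e_\alpha\nu)^{1/2}$ identifies the dagger affinoid $\Omega=\{|\nu|\leq\eta\}$ in~$C_{q,x}$ with the one defined by the same inequality in~$Z_\alpha$.

Consider the part of the de Rham complex of~$\Omega$ which is odd in~$\tilde w$ and on which~$\zeta$ acts as~$\zeta^i$. It consists of the functions $z^i\tilde wf$ and the forms~$f\omega_i^\alpha$, where~$f$ is an overconvergent function of~$\nu$. Using $\rd\nu=q(1+\nu)\rd z/z$, we find
\[
\rd(z^i\tilde wf)=(\partial f)\,\omega_i^\alpha\,,\qquad\partial f=i\nu f+q(1+\nu)\bigl(\tfrac12f+\nu f'\bigr)\,.
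\]
On any disc of radius between~$\eta$ and~$1$, the second term has norm at most $|q|\,\|f\|$, while the first has norm at least~$\eta\|f\|$. Hence the space of functions is the topological direct sum of the constants and the image of~$\partial$. This part of $\rH^1_\deR(\Omega)$ is therefore one-dimensional, with basis~$\omega_i^\alpha$.

It follows that restriction identifies the new part of the cohomology of~$Z_\alpha$ with the odd new part of the cohomology of~$\Omega$. This holds for de Rham cohomology, and so for Hyodo--Kato cohomology. Composing its inverse with restriction from~$C_{q,x}$ gives the first component of our map. The relations
\[
\partial(\nu^l)=\bigl(i+q(l+\tfrac12)\bigr)\nu^{l+1}+q(l+\tfrac12)\nu^l
\]
show that it sends $\omega_i=c_\alpha^{-1}(1+e_\alpha\nu)^{-1/2}\omega_i^\alpha$ to $c_\alpha^{-1}\Phi_i(e_\alpha)\omega_i^\alpha$. The second component is defined in the same way, and~\eqref{eq:periods} follows.

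The form~$z^q\omega_i$ has no residues, since its poles are fixed by~$\mu_q$. By the same relations its image is
\[
\bigl(c_\alpha^{-1}(\alpha+O(q))\,\omega_i^\alpha,\ c_\beta^{-1}(\beta+O(q))\,\omega_i^\beta\bigr)\,.
\]
As $\alpha\neq\beta$, this is linearly independent of~\eqref{eq:periods} for large~$n$, so our map is bijective. All of the estimates are uniform near~$x$.
\end{proof}
\end{lem}

Now choose a finite Galois extension~$K'/K$ containing~$K_n$ over which the Jacobians of~$Z_\alpha$ and~$Z_\beta$, which have complex multiplication, acquire good reduction. Let~$L/\bQ_p$ be a large finite extension containing~$E_n$, and fix $\tau\colon K'\hookrightarrow L$. For~$x'$ near~$x$, let~$V(x')$ be the $L$-linear dual of the fibre of~$\bM\otimes_RL$ at~$x'$. Since~$\iota$ exchanges the eigenspaces for inverse characters of~$\mu_q$, the $G_{K_n}$-representation~$V(x')$ is isomorphic to the $\chi$-eigenspace of $\rH^1_\et(C_{q,x'},L)$, for a faithful character $\chi\colon\mu_q\to L^\times$ independent of~$x'$.

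By Lemma~\ref{lem:splitting}, $V(x)$ is crystalline over~$K'$. Its Weil--Deligne representation~$\dD$ is the component of $\sD_\cris(V(x)|_{G_{K'}})$ at the restriction of~$\tau$ to the maximal absolutely unramified subfield~$K_0'$ of~$K'$. The lemma decomposes it as a sum of two lines $\dD=\dD_\alpha\oplus\dD_\beta$.

\begin{lem}\label{lem:characters}
For large~$n$, the ratio of the characters by which the Weil group of~$K_n$ acts on~$\dD_\alpha$ and~$\dD_\beta$ is non-trivial, and has $p$-power order.
\begin{proof}
The curve~$Z_\beta$ is the twist of~$Z_\alpha$ by the $\mu_q$-valued Kummer class of $\alpha/\beta=\alpha^2$. So the ratio is the composite of this class with~$\chi^{\pm1}$. As~$\alpha$ is not a root of unity, $\alpha^2$ is not a $q$th power in~$K$ for large~$n$. It is then not a $q$th power in~$K_n$, since $\rH^1(\Gal(K_n/K),\mu_q)=0$ for odd~$p$.
\end{proof}
\end{lem}

For~$g$ in the inertia subgroup of~$\Gal(K'/K)$, the embeddings~$\tau$ and~$\tau g$ agree on~$K_0'$. So the $\tau g$-component of the Hodge filtration is a line $\Fil_g\subset\dD$. To describe it, let $i=i(g)$ be the integer in~$(0,q)$ with $\tau g(\zeta)^i=\chi(\zeta)$ for all $\zeta\in\mu_q$. The $\tau g$-component of the de Rham comparison identifies~$\dD$ with $\rH^1_\deR(C_{q,x}/K)_i\otimes_{K,\tau}L$, and~$\Fil_g$ with the span of~$\omega_i$. In particular, \eqref{eq:periods} shows that~$\Fil_g$ is different from~$\dD_\alpha$ and from~$\dD_\beta$.

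\subsection{A cross-ratio}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
For~(1), let~$K''/K_n$ have degree at most~$2$. By Lemma~\ref{lem:characters}, the two characters in~$\dD$ remain distinct over~$K''$. A $G_{K''}$-equivariant endomorphism of~$V(x)$ therefore preserves the three distinct lines $\dD_\alpha,\dD_\beta,\Fil_1$, and so is a scalar. As $W_n\otimes_{E_n}L\cong\End^0(V(x))$, this gives~(1).

For~(2), take~$n$ so large that~$K_n/K$ is ramified. We can then choose~$g$ such that $i=i(1)$ and $i'=i(g)$ are different. Let~$\fX$ be the space of framed deformations of the reduction of~$V(x)$ which become crystalline over~$K'$, with Hodge--Tate weights in the same range as~$V(x)$. Choose an element of the Weil group of~$K_n$ with distinct eigenvalues on~$\dD$. Near~$V(x)$ on~$\fX$, its two eigenlines vary analytically, and so do~$\Fil_1$ and~$\Fil_g$. The cross-ratio of these four lines is thus an analytic function~$I$ near~$V(x)$. Its value depends only on the isomorphism class of the representation.

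We compute~$I$ at~$V(x')$ for~$x'$ very close to~$x$. Let~$\alpha'$ and $\beta'=1/\alpha'$ be the roots near~$\alpha$ and~$\beta$. Scaling~$z$ by the root $(\alpha'/\alpha)^{1/q}\in K$ close to~$1$ identifies~$Z_{\alpha'}$ with~$Z_\alpha$, and~$\omega_i^{\alpha'}$ with $(\alpha'/\alpha)^{i/q}\omega_i^\alpha$. The same applies to~$\beta$. So Lemma~\ref{lem:splitting} identifies the Weil--Deligne representation of~$V(x')$ with the fixed space $\dD_\alpha\oplus\dD_\beta$. By~\eqref{eq:periods}, the slope of~$\Fil_1$ is then a non-zero constant times
\[
\Bigl(\frac{\alpha'}{\alpha}\Bigr)^{2i/q}\cdot\frac{c_{\beta'}}{c_{\alpha'}}\cdot\frac{\Phi_i(e_{\alpha'})}{\Phi_i(e_{\beta'})}\,,
\]
and the slope of~$\Fil_g$ is given by the same formula with~$i'$ in place of~$i$. The cross-ratio is the quotient of the two slopes. Since $\rd\alpha/\alpha=2\,\rd t/(\alpha-\beta)$, we obtain
\begin{equation}\label{eq:cross-ratio}
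\frac{\rd}{\rd x'}\log I(V(x'))\Big|_{x'=x}=\frac{4(i-i')}{q(\alpha-\beta)}+O(q)\,.
\end{equation}
The integer $i-i'$ is not divisible by~$q$, so the first term has norm greater than $|\alpha-\beta|^{-1}$. Hence~\eqref{eq:cross-ratio} is non-zero for large~$n$.

The chosen path identifies the fibre at $x+p^m\xi$ with~$V_n$, on which~$\sigma$ now acts as $\rho_n(c_m(\sigma))\sigma$. All of these representations of~$G_{K_n}$ have the same determinant, so~$\theta$ has trace zero on~$G_{K_n}$. Their duals give points of~$\fX$ converging to~$V(x)$. If~$f$ is an analytic function of the matrices of a finite set of generators of~$G_{K_n}$, then its value at the $m$th point is
\[
f(V(x))+p^m\,\rd f(\theta)+o(p^m)\,.
\]
Applying this to the equations of~$\fX$ shows that~$\theta$ is tangent to~$\fX$. So it defines a potentially crystalline self-extension, and its class lies in~$\rH^1_g$. (Membership of~$\rH^1_g$ can be tested after finite extensions of the base and coefficient fields.)

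Suppose that~$\theta$ is a coboundary on~$G_{K_n}$. After conjugating the $m$th representation by $1+p^mw$ for a suitable fixed~$w$, it differs from~$V(x)$ by~$o(p^m)$. Therefore $I(V(x+p^m\xi))-I(V(x))=o(p^m)$, and~\eqref{eq:cross-ratio} forces $\xi=0$.
\end{proof}

\section{Analytic continuation of global classes}\label{s:global}

Enlarging~$\Sigma$ only strengthens Theorem~\ref{thm:main}, so we assume from now on that~$M$ is unramified outside~$\Sigma$.

\subsection{Adjoint Selmer groups}

The automorphic input consists of the following two theorems.

\begin{thm*}[{\cite[Theorem~5.4.1]{blggt}}]
An irreducible, regular, totally odd, polarised weakly compatible system over a totally real field becomes automorphic over a finite totally real Galois extension.
\end{thm*}

\begin{thm*}[{\cite[Theorem~B]{newton-thorne}}]
Let~$\Pi$ be a non-CM regular algebraic cuspidal automorphic representation of~$\GL_2$ over a totally real field~$F'$, and let~$r$ be any of its $p$-adic Galois representations. Then $\rH^1_f(F',\ad r)=0$.
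\end{thm*}

The second theorem makes no assumption on the residual representation. This matters, since~$V_n$ is residually reducible.

\begin{prop}\label{prop:selmer}
For large~$n$, the only class in $\rH^1(G_\Sigma,W_n)$ which lies in $\rH^1_g(G_v,W_n)$ for all $v\mid p$ is zero.
\begin{proof}
By Proposition~\ref{prop:local}(1), the $E_n$-linear $G_{F_n}$-endomorphisms of~$V_n$ are scalars. So $\bQ(\zeta+\zeta^{-1})$ is its own centraliser in $\End_{F_n}(J_n)\otimes\bQ$. By Faltings' theorem \cite{faltings}, every member of the two-dimensional compatible system attached to~$J_n$ over the totally real field~$F_n$ is then absolutely irreducible. This system is regular and has cyclotomic determinant. Hence it arises from a cuspidal representation~$\Pi$ over some finite totally real extension~$F'$ of~$F_n$.

Suppose that~$\Pi$ had CM. Then the identity component of the Zariski closure of the image of~$G_{F_n}$ on~$V_n$ would be a torus. This torus is not central, since the Hodge--Tate weights are distinct. Its two eigenlines would be preserved by a subgroup of index at most~$2$ in~$G_{F_n}$, which contradicts Proposition~\ref{prop:local}(1). So $\rH^1_f(F',W_n)=0$.

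The local Galois representations attached to a cuspidal~$\Pi$ are generic. Thus for~$W_n$ over~$F'$ we have $\rH^1_f=\rH^1_g$ at places above~$p$ and $\rH^1_f=\rH^1$ at all other finite places; see \cite[\S1]{newton-thorne}. A class as in the statement therefore restricts to zero over~$F'$, and so is zero.
\end{proof}
\end{prop}

\subsection{Modules over a skew Iwasawa algebra}

Let $\Lambda=R\llbrack\Gamma\rrbrack$ be the completed skew group ring. It is the ring of $\iota$-invariants in the Iwasawa algebra of the compact $p$-adic Lie group $\bZ_p(1)\rtimes\Gamma$. That algebra is Noetherian \cite{lazard} and contains~$\Lambda$ as a bimodule summand, so~$\Lambda$ is Noetherian. Each~$\Psi_n$ is a non-zero-divisor with $\Psi_n\Lambda=\Lambda\Psi_n$, and each~$E_n$ is a left $\Lambda$-module.

\begin{lem}\label{lem:ext}
Let~$Q$ be a finitely generated left $\Lambda$-module. If $\Hom_\Lambda(Q,E_n)=0$ for all large~$n$, then $\Ext^1_\Lambda(Q,E_n)=0$ for all large~$n$.
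\begin{proof}
We may invert~$p$ in~$\Lambda$ and~$Q$. The kernels~$Q[\Psi_n]$ are submodules, and their sum is direct because the~$\Psi_n$ are pairwise coprime in~$R[1/p]$. So $Q[\Psi_n]=0$ for large~$n$. For such~$n$, writing $\Lambda_n=\Lambda/\Psi_n\Lambda$ and $Q_n=Q/\Psi_nQ$, we have
\[
\Ext^i_\Lambda(Q,E_n)=\Ext^i_{\Lambda_n}(Q_n,E_n)\qquad\text{for all }i.
\]
The kernel of the action of $\Gamma\subseteq\bZ_p^\times$ on~$E_n$ is procyclic; let~$\gamma$ generate it. Then $\gamma-1$ is central in~$\Lambda_n$, and $\Lambda_n/(\gamma-1)=\End_{E_n^\Gamma}(E_n)$ by Galois theory. The only simple module of this algebra is~$E_n$. So the vanishing of $\Hom(Q_n,E_n)$ means that $\gamma-1$ is surjective on~$Q_n$. As~$Q_n$ is Noetherian, $\gamma-1$ is bijective on it. Thus $\gamma-1$ acts on each $\Ext^i_{\Lambda_n}(Q_n,E_n)$ both bijectively and as zero.
\end{proof}
\end{lem}

For an integer $d\geq1$, let~$B_d$ be the $\bQ_p$-Banach algebra of analytic functions on the disc $|y|\leq p^{-1/d}$, and let~$A_d$ be its unit ball. The map $R\to A_d$ is continuous for the $p$-adic topology on~$A_d$. An element $\gamma\in\Gamma$ multiplies~$y$ by a unit of~$R$, which tends to~$1$ as $\gamma\to1$. It follows that~$\Lambda$ acts continuously on~$A_d$ and~$B_d$. There are $\Lambda$-linear maps $B_d\to B_d/y^k=\bQ_p[y]/y^k$, and $B_d\to E_n$ whenever $d\geq\phi(p^n)/2$.

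For a Hausdorff topological $\Lambda$-module~$B$, let~$G_\Sigma$ act diagonally on $W\otimes_RB$. We call a tuple $\theta=(\theta_v)_{v\mid p}$ of cocycles $\theta_v\colon G_v\to W\otimes_RB$ \emph{global} if its tuple of classes lies in the image of $\rH^1(G_\Sigma,W\otimes_RB)$.

\begin{prop}\label{prop:continuation}
The following holds for all large~$n$ and all $d\geq\phi(p^n)/2$. Let~$\theta$ be a tuple of local cocycles with values in $W\otimes_RB_d$ which is global modulo~$y^k$ for every~$k$. Then its specialisation to~$W_n$ is global.
\begin{proof}
Let~$G$ be the Galois group over~$F$ of the largest pro-$p$ extension of~$F(\mu_p)$ unramified outside~$\Sigma$. It is topologically finitely generated. By Lemma~\ref{lem:family}(2) the action on $W\otimes_RB$ factors through~$G$. When~$B$ is finite-dimensional over~$\bQ_p$, so does every cocycle of~$G_\Sigma$. Fix a place $v_0\mid p$ and consider the map
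\begin{align*}
\lambda_B\colon\rZ^1(G,W\otimes_RB)\times\prod_{v\mid p,\ v\neq v_0}W\otimes_RB&\longrightarrow\prod_{v\mid p}\rZ^1(G_v,W\otimes_RB)\\
(\kappa,(w_v))&\longmapsto(\kappa|_{G_v}-\partial w_v)_v\,,
\end{align*}
where~$\partial$ is the coboundary and $w_{v_0}=0$. For finite-dimensional~$B$, its image is the set of global tuples.

As functors of~$B$, both sides are represented by finitely generated $\Lambda$-modules. To see this, choose a basis of~$W$. Then a group $H\in\{G,G_v\}$ acts on $W\otimes_RB=B^3$ through a continuous homomorphism $H\to\GL_3(\Lambda)$. Write~$H$ as a quotient of a free profinite group~$\widetilde H$ on~$l$ generators. Let $D\colon\widetilde H\to\mathrm{Mat}_{3\times3l}(\Lambda)$ be the cocycle whose value on the $a$th generator is the identity in the $a$th block and zero elsewhere. The cocycles $\widetilde H\to B^3$ are exactly the maps $h\mapsto D(h)b$ for $b\in B^{3l}$. Such a cocycle descends to~$H$ if and only if $D(h)b=0$ for all $h\in\ker(\widetilde H\to H)$. So $\rZ^1(H,W\otimes_R-)$ is represented by the quotient of~$\Lambda^{3l}$ by the rows of these matrices.

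By the Yoneda Lemma, we therefore have $\lambda_B=\Hom_\Lambda(f,B)$ for a morphism $f\colon P_{\rm loc}\to P_{\rm gl}$ of finitely generated $\Lambda$-modules. Let~$Q$ be the cokernel of~$f$, so that $\Hom_\Lambda(Q,E_n)=\ker\lambda_{E_n}$.

We claim that this kernel vanishes for large~$n$. If $(\kappa,(w_v))$ lies in it, then the class of~$\kappa$ is trivial at each $v\mid p$, so $\kappa=\partial w$ by Proposition~\ref{prop:selmer}. Then $w-w_v$ is $G_v$-invariant, and so is zero by Proposition~\ref{prop:local}(1). As $w_{v_0}=0$, the claim follows. Lemma~\ref{lem:ext} now gives $\Ext^1_\Lambda(Q,E_n)=0$ for large~$n$.

Regard~$\theta$ as a homomorphism $P_{\rm loc}\to B_d$. Modulo each~$y^k$ it factors through~$f$. Since $\bigcap_ky^kB_d=0$, the map~$\theta$ itself kills~$\ker f$. So its specialisation is a homomorphism from the image of~$f$ to~$E_n$. The obstruction to extending this to~$P_{\rm gl}$ lies in $\Ext^1_\Lambda(Q,E_n)=0$. Hence the specialisation lies in the image of~$\lambda_{E_n}$.
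\end{proof}
\end{prop}

\section{Transversality of the $\bQ_p$-pro-unipotent Kummer map}\label{s:main}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The kernels of~\eqref{eq:transverse} form a decreasing sequence of subspaces of the finite-dimensional space $\bigoplus_{v\mid p}F_v$. So it suffices to show that a vector $\xi=(\xi_v)$ which lies in all of them is zero. We may scale~$\xi$ so that $|\xi_v|\leq1$ for all~$v$. Fix~$n$ large enough for Propositions~\ref{prop:local}, \ref{prop:selmer} and~\ref{prop:continuation}, and fix $d\geq\phi(p^n)/2$.

Let $v\mid p$. For large~$m$, choose an \'etale path from~$x$ to $x+p^m\xi_v$ inside the disc~$\Delta(m)$, and let $c_{m}\colon G_v\to\pi_1^\et(X_{\overline F},x)$ be its cocycle. The disc is $G_v$-stable, so~$c_m$ takes values in the image of~$\pi(m)$. Apply Lemma~\ref{lem:lipschitz} with $A=\End_R(M)\otimes_RA_{d+1}$. It shows that, for some~$c$, the functions
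\[
\theta_m=p^{-m}\bigl(\rho(c_m)-1\bigr)
\]
all take values in $p^{-c}\End_R(M)\otimes_RA_{d+1}$. They satisfy
\begin{equation}\label{eq:almost_cocycle}
\theta_m(\sigma\sigma')=\theta_m(\sigma)+\sigma\theta_m(\sigma')+p^m\,\theta_m(\sigma)\cdot\sigma\theta_m(\sigma')\,.
\end{equation}
The image of~$A_{d+1}$ in~$B_d$ is relatively compact. After passing to a subsequence, we may thus assume that the~$\theta_m$ converge in $\End_R(M)\otimes_RB_d$ on a finite set of topological generators of~$G_v$.

Put $\mathcal L=p^{-c}\End_R(M)\otimes_RA_d$. By~\eqref{eq:almost_cocycle}, the reduction of~$\theta_m$ to $\mathcal L/p^l\mathcal L$ is a continuous cocycle once $m\geq l+c$, and so is determined by its values on the generators. Hence the~$\theta_m$ converge uniformly to a cocycle. Let $\theta_v\colon G_v\to W\otimes_RB_d$ be its trace zero part, and put $\theta=(\theta_v)_{v\mid p}$.

We claim that~$\theta$ is global modulo each~$y^k$. Let $N=2k$. Apply Lemma~\ref{lem:lipschitz} to the completed group ring of the free pro-$p$ fundamental group of~$X_{\overline F}$, modulo the $(N+1)$st power of its augmentation ideal. This shows that $\log c_m=O(p^m)$ in~$\fu_N$. By Lemma~\ref{lem:other_cocycles}, along a further subsequence $p^{-m}\log c_m$ tends to a cocycle representing~$\rd j(\xi_v)$. Therefore the class of~$\theta_v$ modulo~$y^k$ is the image of~$\rd j(\xi_v)$ under the map
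\[
\fu_N\longrightarrow W\otimes_R\bQ_p[y]/y^k
\]
obtained by differentiating Lemma~\ref{lem:family}(3) and projecting to trace zero. This map is $G_\Sigma$-equivariant, and~$\rd j(\xi)$ comes from $\rH^1(G_\Sigma,\fu_N)$ by assumption. The claim follows.

By Proposition~\ref{prop:continuation}, the specialisation of~$\theta$ to~$W_n$ comes from a class $\kappa\in\rH^1(G_\Sigma,W_n)$. By Proposition~\ref{prop:local}(2), $\kappa$ lies in~$\rH^1_g$ at every $v\mid p$. So $\kappa=0$ by Proposition~\ref{prop:selmer}. The specialisation of each~$\theta_v$ is then a coboundary, and Proposition~\ref{prop:local}(2) gives $\xi_v=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:varieties}]
Choose $f_1,\dots,f_r\colon Y\to X$ whose differentials span the cotangent space at~$x$. Enlarge~$\Sigma$ so that it is admissible for each pointed curve $(X,f_a(x))$. Lemma~\ref{lem:other_cocycles}, applied to the images of the cocycles~$b_{x'}$, shows that $f_{a*}\circ\rd j=\rd j\circ\rd f_a$. So if~$\xi$ lies in the kernel of~\eqref{eq:transverse} for~$(Y,x)$, then~$\rd f_a(\xi)$ lies in the kernel for~$(X,f_a(x))$. For large~$N$, Theorem~\ref{thm:main} gives $\rd f_a(\xi)=0$ for all~$a$, and so $\xi=0$.

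On~$M_{0,n}$ we may take the~$f_a$ to be the forgetful maps to $M_{0,4}=X$. For general~$Y$, let $g_1,\dots,g_r$ be local parameters at~$x$. Then the functions $f_a=2+g_a$ map any small enough Zariski neighbourhood of~$x$ into $\bP^1\smallsetminus\{0,1,\infty\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Take $\Sigma=S\cup\{p,\infty\}$. For $k\geq2$, the map
\begin{equation}\label{eq:tate_localisation}
\rH^1(G_\Sigma,\bQ_p(k))\to\rH^1(G_p,\bQ_p(k))
\end{equation}
is injective. Indeed, a class in its kernel is locally trivial everywhere, since $\rH^1(G_\ell,\bQ_p(k))=0$ for $\ell\neq p$. A non-zero such class would cut out an unramified $\bZ_p$-extension of~$\bQ(\mu_{p^\infty})$, and there is none when~$p$ is regular.

For $k\geq2$ we also have $\rH^2(G_\Sigma,\bQ_p(k))=0$ by Soul\'e's theorem \cite{soule}, while $\rH^2(G_p,\bQ_p(k))=0$ and every class in $\rH^1(G_p,\bQ_p(k))$ is crystalline. So for $N\geq2$ the maps
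\[
\Sel_N^H\to\Sel_{N-1}^H\qquad\text{and}\qquad\rH^1(G_p,U_N)\to\rH^1(G_p,U_{N-1})
\]
are torsors under vector groups, and localisation is equivariant for a direct sum of copies of~\eqref{eq:tate_localisation}. It is a closed immersion on $\Sel_1^H=H$ by hypothesis, so by induction it is a closed immersion on every~$\Sel^H_N$.

The tangent space at~$j(x)$ to the image of~$\Sel_N^H$ is therefore contained in $\loc(\rH^1(G_\Sigma,\fu_N))$. For large~$N$, Theorem~\ref{thm:main} shows that it does not contain the image of~$\rd j$. So some function in the ideal of the image of~$\Sel_N^H$ pulls back to a function with non-zero derivative at~$x$. This is the required Kim function.
\end{proof}

\end{document}
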